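\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=2.2em,itemsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claimnum}{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\per}{per}
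\DeclareMathOperator{\Var}{Var}

\title{Ray-shooting depth and colorful overlap in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every continuous map from the $(d-1)$-skeleton of the simplex on $n$ vertices to $\R^d$, there is a point that cannot be joined to infinity without meeting the images of at least $(n/(d+1))^d$ faces of dimension $d-1$. The constant is optimal. The affine case solves the ray-shooting depth problem, which was open for $d\ge3$, and strengthens the sharp first selection lemma recently proved by Norin.

The same argument removes the error terms from Norin's topological overlap theorem, places the overlap constant of the complete $(d+1)$-partite complex between $\ee^{-d}$ and $\sqrt{d+1}\,\ee^{-d}$, and gives an asymptotically optimal topological Tverberg theorem for matroids of rank $d+1$.
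\end{abstract}

\section{Introduction}\label{sec:intro}

Fix an integer $d\ge1$. Let $X$ be a finite pure $d$-dimensional simplicial complex on a vertex set $V$, and let $X(d)$ be the set of its \emph{facets}, the faces of dimension $d$. For a continuous map $f:|X|\to\R^d$ we write $f(\sigma)$ for the image of the closed face $\sigma$, and put
\[
 G_y=\{\sigma\in X(d):y\in f(\sigma)\},\qquad \ov(f)=\max_{y\in\R^d}|G_y|.
\]
Two constants appear throughout:
\[
 \theta_d=\frac{(d+1)!}{(d+1)^{d+1}},\qquad \beta_d=\Bigl(\frac d{d+1}\Bigr)^d>\frac1{\ee}.
\]

\subsubsection*{Previous work}

Let $X$ be the $d$-skeleton of the simplex on $n$ vertices. A positive fraction of its facets always have images with a common point. For affine maps this is the first selection lemma of Boros and F\"uredi~\cite{BF} and B\'ar\'any~\cite{Barany}, and for continuous maps it is a theorem of Gromov~\cite{Gromov}. Bukh, Matou\v sek, and Nivasch~\cite{BMN} found point sets in general position for which the fraction is at most $\theta_d+o(1)$. Norin~\cite{Norin}, with a proof that he credits to GPT-6 Astra, recently established the matching lower bound:
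\begin{equation}\label{eq:norin}
 \ov(f)\ge\Bigl(\frac{n-N_d}{d+1}\Bigr)^{d+1}-N_d\binom{n-1}{d}
\end{equation}
for all continuous $f$ and $n>N_d$, where $N_d$ is an explicit constant.\footnote{The paper~\cite{Norin} also mentions, without stating it, a strengthening of~\eqref{eq:norin} in an accompanying Lean formalization. We have not compared our bound with that one.}

Three related problems are not covered by this result. The first concerns rays. The \emph{ray-shooting depth} of a point $y$ with respect to $n$ points in $\R^d$ is the least number of $(d-1)$-simplices spanned by these points that a ray from $y$ meets. Fox, Gromov, Lafforgue, Naor, and Pach~\cite{FGLNP} showed that in the plane some point has depth at least $n^2/9$. The corresponding bound $(n/(d+1))^d$ in higher dimensions is posed as an open problem in the survey of De Loera, Goaoc, Meunier, and Mustafa~\cite[\S7]{DGMM}.\footnote{It is written there as $\lceil n/(d+1)\rceil^d$. The rounding must be dropped when $d+1$ does not divide $n$: for four points in convex position in the plane, the largest depth is~$3$.}

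The second concerns colors. Let $X$ be the complete $(d+1)$-partite complex with $n$ vertices in each part, and put
\[
 c_d^{\mathrm{col}}=\liminf_{n\to\infty}\ \min_f\frac{\ov(f)}{n^{d+1}},
\]
with $f$ ranging over continuous maps. Even for affine maps, the best lower bounds we know of are $1/(d+1)!$, due to Karasev~\cite{Karasev}, and $2d/((d+1)(d+1)!)$, due to Jiang~\cite{Jiang}.

The third concerns matroids, viewed as complexes of independent sets. Overlap bounds are known for highly symmetric matroids; see Lubotzky, Meshulam, and Mozes~\cite{LMM}. For an arbitrary matroid of rank $d+1$ with $b$ disjoint bases, B\'ar\'any, Kalai, and Meshulam~\cite{BKM} proved that every continuous map to $\R^d$ has $\sqrt b/4$ disjoint faces whose images share a point. They proposed a connectivity conjecture aimed at a better bound, which Blagojevi\'c, Haase, and Ziegler~\cite{BHZ} disproved. Linear bounds are known in special cases, such as partition matroids~\cite{BMZ}.

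\subsubsection*{Our results}

We solve the ray-shooting problem, for continuous maps and with arbitrary paths in place of rays.

\begin{theorem}\label{thm:ray}
Let $n\ge d$, let $K$ be the $(d-1)$-skeleton of the simplex on $n$ vertices, and let $f:|K|\to\R^d$ be continuous. There is a point $y\in\R^d$ such that every path from $y$ to a point outside $\conv f(|K|)$ meets the images of at least
\[
 \Bigl(\frac n{d+1}\Bigr)^d
\]
faces of dimension $d-1$.
\end{theorem}

To compare this with the first selection lemma, let $y$ have ray-shooting depth $R$ with respect to $n$ distinct points. For each of these points $p\ne y$, shoot a ray from $y$ directly away from $p$. Every $(d-1)$-simplex that meets the ray and does not have $p$ as a vertex forms with $p$ a $d$-simplex containing $y$. Hence
\[
 (d+1)\,|G_y|\ge(n-1)\Bigl(R-\binom{n-1}{d-1}\Bigr).
\]
So Theorem~\ref{thm:ray} implies the sharp first selection lemma. By the same inequality, the point sets of~\cite{BMN} show that its constant cannot be improved, even for affine maps and straight rays.

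Our second result contains Norin's theorem. Let $k\ge1$ and $s\ge0$ satisfy $k+s=d+1$, and let $V$ be partitioned into nonempty sets $V_0,\ldots,V_s$ with $|V_0|\ge k$. The \emph{join of type $k$} is the complex whose facets consist of $k$ vertices from $V_0$ and one vertex from each of $V_1,\ldots,V_s$. Type $d+1$ gives the $d$-skeleton of a simplex, and type $1$ gives the complete $(d+1)$-partite complex.

\begin{theorem}\label{thm:join}
If $X$ is a join of type $k$, then every continuous map $f:|X|\to\R^d$ satisfies
\[
 \ov(f)\ge\beta_d^{\,s}\Bigl(\frac{|V_0|}k\Bigr)^k|V_1|\cdots|V_s|.
\]
In particular, $\ov(f)\ge(n/(d+1))^{d+1}$ for the $d$-skeleton of the simplex on $n\ge d+1$ vertices.
\end{theorem}

Thus~\eqref{eq:norin} holds with $N_d$ replaced by zero. For $k=d$, as for $k=d+1$, the bound is asymptotic to $\theta_d|X(d)|$, which is optimal by Proposition~\ref{prop:upper}. For $k=1$, that proposition and Stirling's inequality give the upper bounds in the following corollary.

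\begin{corollary}\label{cor:col}
For every $d\ge1$,
\[
 \ee^{-d}<\Bigl(\frac d{d+1}\Bigr)^{d^2}\le c_d^{\mathrm{col}}\le\theta_d\le\sqrt{d+1}\;\ee^{-d}.
\]
\end{corollary}

The lower bound exceeds Jiang's for every $d\ge3$, and it determines the exponential rate of $c_d^{\mathrm{col}}$. We have not been able to close the remaining gap. As we explain in Section~\ref{sec:remarks}, the equality $c_d^{\mathrm{col}}=\theta_d$ would contain the van der Waerden permanent inequality.

\begin{theorem}\label{thm:matroid}
Let $X$ be a matroid of rank $d+1$ and let $f:|X|\to\R^d$ be continuous.
\begin{enumerate}
\item $\ov(f)\ge\ee^{-2(d+1)}|X(d)|$.
\item If $X$ has $b$ disjoint bases, then there are at least $(1-o(1))b$ disjoint bases whose images have a common point. Here $o(1)$ depends only on $b$ and $d$, and tends to zero as $b\to\infty$.
\end{enumerate}
\end{theorem}

Part~(b) is asymptotically optimal: if $X$ has $(d+1)b$ vertices and $f$ is a generic affine map, then no $b+1$ disjoint faces have images with a common point.

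All of these results come from one statement about entropy. The \emph{base polytope} of $X$ is $P=\conv\{\one_\sigma:\sigma\in X(d)\}\subseteq\R^V$. A probability distribution $\pi$ on $X(d)$ has \emph{marginal vector} $\sum_\sigma\pi_\sigma\one_\sigma\in P$ and entropy $H(\pi)=-\sum_\sigma\pi_\sigma\log\pi_\sigma$. For $q\in P$ put
\[
 h(q)=-\sum_{v\in V}q_v\log q_v.
\]
Logarithms are natural, and $0\log0=0$.

\begin{theorem}\label{thm:entropy}
Let $X$ be a join of type $k$ or a matroid of rank $d+1$. Let $f:|X|\to\R^d$ and $q:\R^d\to P$ be continuous. There are a point $y\in\R^d$ and a probability distribution $\pi$ on $G_y$ with marginal vector $q(y)$ such that
\[
 H(\pi)\ge\begin{cases}h(q(y))+s\log\beta_d&\text{in the case of a join},\\ h(q(y))-(d+1)&\text{in the case of a matroid}.\end{cases}
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:join} assuming Theorem~\ref{thm:entropy}]
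Take $q$ constant, with coordinates $k/|V_0|$ on $V_0$ and $1/|V_i|$ on $V_i$ for $i\ge1$. Then $\ee^{h(q)}=(|V_0|/k)^k|V_1|\cdots|V_s|$, and $|G_y|\ge\ee^{H(\pi)}$.
\end{proof}

\subsubsection*{Proof outline}

We take two ideas from~\cite{Norin}: one should vary the weights of the vertices while keeping the map fixed, and a trace computation bounds the index of the resulting Hessians. The proof in~\cite{Norin} studies a density polynomial at its critical points, and uses that the relevant families of facets are cocycles of the full simplex. We instead study a maximum entropy as a function of the marginal vector. This gives an index bound at every point, for every family of facets.

Let $\Phi(y,q)$ be the largest entropy of a distribution on $G_y$ with marginal vector $q$, minus a comparison function $S(q)$. (To make $\Phi$ continuous, we allow facets outside $G_y$ at a large penalty.) We choose $S$ so that, on every face of $P$ on which no coordinate is identically one, $\Phi(y,\cdot)$ has $d+1$ directions of concavity. A family $q(y)$ has only $d$ parameters. It can therefore be moved, almost without increasing $\Phi$, until every $q(y)$ has a coordinate equal to one. These coordinates name a face of $X$. By Brouwer's theorem, some $y$ lies in the image of the face that it names, and there $\Phi\ge0$.

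For the skeleton of a simplex, $S=h$ works. Each further color costs one direction of concavity, and we recover it by adding $\sum(1-q_v)\log(1-q_v)$ over that color. This is the Bethe correction from the theory of permanents; see Schrijver~\cite{Schrijver}, Vontobel~\cite{Vontobel}, and Gurvits~\cite{GurvitsBethe}. A preliminary move reduces each such color to $d+1$ vertices, after which the correction is at least $\log\beta_d$. The factor $\beta_d$ also occurs in Gurvits's proof of the van der Waerden inequality~\cite{Gurvits}. For Theorem~\ref{thm:ray}, we treat escape paths as the vertices of one extra color. In that case the correction loses nothing.

\subsubsection*{Organization}

Section~\ref{sec:prelim} recalls facts about base polytopes and entropy. Section~\ref{sec:descent} proves the descent theorem that moves the family $q(y)$. Section~\ref{sec:overlap} states the index bound and derives all our results from it. The index bound is proved in Section~\ref{sec:index}.

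\section{Preliminaries}\label{sec:prelim}

For $x\in\R^V$ and $W\subseteq V$ put $x(W)=\sum_{v\in W}x_v$. We regard $\R^W$ as a subspace of $\R^V$, and $|X|$ as the set of probability vectors whose support is a face of $X$. For a face $F$ of a polytope, $F^\circ$ is its relative interior, $\partial F=F\setminus F^\circ$, and $T_F$ is the linear space parallel to $F$. Gradients and Hessians at points of $F^\circ$ are always taken along $T_F$.

\subsubsection*{Base polytopes}

Let $X$ be a matroid of rank $d+1$; joins are examples. Every edge of $P$ is parallel to a difference $\one_u-\one_v$ of unit vectors~\cite{GGMS}. For a face $F$ of $P$, let $W_F$ be the set of coordinates that are not constant on $F$. For $q\in F^\circ$, these are exactly the $v$ with $0<q_v<1$. The pairs $uv$ arising from edges of $F$ form a graph on $W_F$, whose components we call the \emph{blocks} of $F$. Since the edge directions span $T_F$,
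\begin{equation}\label{eq:tangent}
 T_F=\{x\in\R^{W_F}:x(W)=0\text{ for every block }W\}.
\end{equation}
For a block $W$, the sum $q(W)$ is constant on $F$, so it is an integer with
\begin{equation}\label{eq:rank}
 1\le q(W)\le|W|-1.
\end{equation}
For a join, $P$ consists of the $q\in[0,1]^V$ with $q(V_0)=k$ and $q(V_i)=1$ for $i\ge1$. Its faces are obtained by setting coordinates equal to $0$ or $1$, and the blocks of $F$ are the nonempty sets $W_F\cap V_i$.

\subsubsection*{Maximum entropy}

For $c\in\R^{X(d)}$ and $q\in P$, define
\[
 H_c(q)=\max\Bigl\{H(\pi)+\sum_\sigma\pi_\sigma c_\sigma:\pi\text{ has marginal vector }q\Bigr\}.
\]

\begin{lemma}\label{lem:maxent}
The function $(c,q)\mapsto H_c(q)$ is continuous. For every face $F$ of $P$, it is smooth on $\R^{X(d)}\times F^\circ$. For $q\in F^\circ$, let $C$ be the covariance matrix of $\one_\sigma$ when $\sigma$ is drawn from the maximizing distribution. Then $C$ has range $T_F$ and diagonal entries $q_v(1-q_v)$, and
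\[
 \Hess H_c(q)=-C^{-1},
\]
where $C$ is inverted as an operator on $T_F$.
\end{lemma}

\begin{proof}
The function $H_c$ is concave, and it is upper semicontinuous by compactness. Such a function on a polytope is continuous~\cite[Theorem~10.2]{Rockafellar}. Joint continuity follows from $|H_c-H_{c'}|\le\|c-c'\|_\infty$.

The rest is the standard duality for exponential families~\cite[Chapter~3]{WJ}. A distribution with marginal vector in $F$ uses only facets $\sigma$ with $\one_\sigma\in F$. For $\xi\in T_F$, give these facets the probabilities $\exp(c_\sigma+\xi\cdot\one_\sigma-\Lambda)$, where $\Lambda=\Lambda(c,\xi)$ normalizes the sum. The map from $\xi$ to the marginal vector $q$ is a diffeomorphism $T_F\to F^\circ$, depending smoothly on $c$, with derivative $C$. This distribution is the maximizer, and $H_c(q)=\Lambda-\xi\cdot q$. Hence $\nabla H_c(q)=-\xi$ and $\Hess H_c(q)=-C^{-1}$.
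\end{proof}

\section{Descent in a polytope}\label{sec:descent}

In this section $P$ is an arbitrary polytope, $D$ is a closed ball in $\R^r$ with $r\ge0$, and $\Phi:D\times P\to\R$ is continuous. A face $F$ of $P$ is \emph{unstable} for $\Phi$ if
\begin{itemize}
\item the gradient and Hessian of $\Phi(y,q)$ in $q$ exist and are continuous on $D\times F^\circ$, and
\item at each point of $D\times F^\circ$, this Hessian is negative semidefinite on some $(r+1)$-dimensional subspace of $T_F$.
\end{itemize}
The next theorem plays the role that Morse theory plays in~\cite{Norin}.

\begin{theorem}\label{thm:descent}
Let $Q$ be a union of faces of $P$, and suppose that every face not contained in $Q$ is unstable for $\Phi$. For every continuous $g:D\to P$ and every $\varepsilon>0$, there is a continuous $g':D\to Q$ such that
\[
 \Phi(y,g'(y))\le\Phi(y,g(y))+\varepsilon\qquad(y\in D).
\]
\end{theorem}

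We first show that a direction of descent can be chosen continuously.

\begin{lemma}\label{lem:direction}
Let $D'\subseteq\R^r$ be compact and let $\gamma,\zeta>0$. For $y\in D'$, let $a(y)\in\R^N$ be a vector and $A(y)$ a symmetric $N\times N$ matrix, both continuous in $y$. Suppose that every $A(y)$ has at least $r+1$ eigenvalues that are at most $-3\gamma$. Then there is a continuous family of unit vectors $x(y)$ with
\[
 a(y)\cdot x(y)\le\zeta,\qquad x(y)\tp A(y)x(y)\le-\gamma.
\]
\end{lemma}

\begin{proof}
Choose polynomial maps $\tilde a$ and $\tilde A$, with $\tilde A$ symmetric, such that $\|\tilde a-a\|\le\zeta/2$ and $\|\tilde A-A\|\le\gamma/2$ on $D'$; matrices carry the operator norm. Let $M(y)$ be the positive part of $-2\gamma I-\tilde A(y)$, obtained by replacing its negative eigenvalues by zero. Taking the positive part is the nearest-point projection onto the positive semidefinite cone in the Frobenius norm, so $M$ is locally Lipschitz. For $y\in D'$, the rank of $M(y)$ is at least $r+1$. Every unit vector $x$ in its range satisfies $x\tp\tilde A(y)x\le-2\gamma$, and hence $x\tp A(y)x\le-\gamma$.

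Call $z\in\R^N$ \emph{bad} if $M(y)(z-\tilde a(y))=0$ for some $y\in D'$. Near any point of $D'$, a fixed $(r+1)\times(r+1)$ minor of $M$ is nonzero. The corresponding $r+1$ equations express $r+1$ coordinates of $z$ as locally Lipschitz functions of $y$ and the other $N-r-1$ coordinates. The bad set is therefore covered by finitely many locally Lipschitz images of subsets of $\R^{N-1}$, and it has measure zero.

Choose $z$ that is not bad and has $\|z\|\le\zeta/2$. Put $w=z-\tilde a$ and $x=Mw/\|Mw\|$. Then $w\cdot x\ge0$, so $a\cdot x\le(a+w)\cdot x\le\|a+w\|\le\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
We remove the faces not contained in $Q$ one at a time, in order of decreasing dimension. It thus suffices to treat the following situation: $L$ is a union of faces containing $g(D)$, an unstable face $F$ is maximal among the faces in $L$, and $g'$ is required to take values in $L\setminus F^\circ$.

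Within its affine hull, define $F$ by affine inequalities $\ell_1\ge0,\ldots,\ell_p\ge0$, one for each face of codimension one, scaled so that $\ell_j\le1$ on $F$. Put $\varphi=(\ell_1\cdots\ell_p)^{1/(p+1)}$ on $F$, and $\varphi=0$ on $L\setminus F$. Then $\varphi:L\to[0,1]$ is continuous, and it is positive exactly on $F^\circ$. Its Hessian on $F^\circ$ is negative definite. Indeed, its value on a nonzero $x\in T_F$ is
\[
 \varphi\cdot\Bigl(\frac{(\sum_ju_j)^2}{(p+1)^2}-\frac{\sum_ju_j^2}{p+1}\Bigr),\qquad u_j=\frac{d\ell_j(x)}{\ell_j},
\]
and the $u_j$ are not all zero because $F$ is bounded. Put $\Phi_t=\Phi+t\varphi$. We will increase $t$ slowly, which forces the family toward $\partial F$.

Fix $o\in F^\circ$. Let $\Theta:L\setminus\{o\}\to L\setminus F^\circ$ be radial projection from $o$ on $F$, and the identity elsewhere. By compactness there is $\alpha\in(0,\varphi(o))$ such that
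\begin{equation}\label{eq:radial}
 |\Phi(y,\Theta(q))-\Phi(y,q)|\le\varepsilon/3\qquad\text{whenever }\varphi(q)\le\alpha.
\end{equation}
Set
\[
 t_0=\frac\varepsilon3,\qquad t_1=\frac{2\max|\Phi|+\varepsilon}{\alpha},\qquad\eta=\frac{\varepsilon}{9(t_1+1)}.
\]

\begin{claimnum}\label{cl:step}
There is $\kappa\in(0,1]$ with the following property. For every $t\in[t_0,t_1]$ and every continuous $u:D\to L$, there is a continuous $u^+:D\to L$ with
\[
 \Phi_{t+\kappa}(y,u^+(y))\le\Phi_t(y,u(y))+3\eta\kappa\qquad(y\in D).
\]
\end{claimnum}

\begin{proof}
The set $Z=\{\varphi\ge\eta/2\}$ is a compact subset of $F^\circ$. Since $F$ is unstable and $\Hess\varphi$ is negative definite, there is $\gamma>0$ such that $\Hess\Phi_t$ has at least $r+1$ eigenvalues at most $-3\gamma$ throughout $D\times Z$, for all $t\ge t_0$. Choose $\delta>0$ so small that $\kappa=\gamma\delta^2/4\le1$ and the following holds for all $y\in D$ and $t\in[t_0,t_1]$. If a point of $Z$ is moved along $T_F$ by at most $\delta$, then it stays in $F^\circ$, the value of $\varphi$ changes by at most $\eta$, and $\Hess\Phi_t$ changes by at most $\gamma/2$.

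Given $t$ and $u$, apply Lemma~\ref{lem:direction} on $D'=u^{-1}(Z)$ to the gradient and Hessian of $\Phi_t$ at $(y,u(y))$, with $\zeta=\eta\kappa/\delta$. This gives unit vectors $x(y)\in T_F$. Let $\chi(y)\in[0,1]$ be a continuous function of $\varphi(u(y))$ that equals $0$ when this value is at most $\eta/2$, and $1$ when it is at least $\eta$. Put $u^+=u+\delta\chi x$ on $D'$, and $u^+=u$ elsewhere. Then $u^+$ is continuous, and Taylor's theorem gives
\[
 \Phi_t(y,u^+(y))\le\Phi_t(y,u(y))+\eta\kappa-\kappa\chi(y)^2.
\]
Passing from $\Phi_t$ to $\Phi_{t+\kappa}$ adds $\kappa\varphi(u^+(y))$ to the left side. If $\varphi(u(y))\ge\eta$, this is at most $\kappa=\kappa\chi(y)^2$. Otherwise it is at most $2\eta\kappa$.
\end{proof}

Starting from $g$ and $t=t_0$, apply Claim~\ref{cl:step} until $t$ first exceeds $t_1$. We obtain a continuous $u:D\to L$ with
\[
 \Phi(y,u(y))+t_1\varphi(u(y))\le\Phi(y,g(y))+t_0+3\eta(t_1+1)=\Phi(y,g(y))+2\varepsilon/3.
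\]
By the choice of $t_1$, we have $\varphi(u(y))\le\alpha$ for all $y$. By~\eqref{eq:radial}, the map $g'=\Theta\circ u$ is as required.
\end{proof}

\section{Entropy and the overlap bounds}\label{sec:overlap}

\subsection{The index bound}

Let $X$ be as in Theorem~\ref{thm:entropy}, with base polytope $P$. In the matroid case put $V_0=\varnothing$. In both cases define
\begin{equation}\label{eq:S}
 S(q)=h(q)+\sum_{v\in V\setminus V_0}(1-q_v)\log(1-q_v).
\end{equation}

\begin{theorem}\label{thm:index}
Let $F$ be a face of $P$ of positive dimension, let $q\in F^\circ$, and let $c\in\R^{X(d)}$.
\begin{enumerate}
\item The Hessian of $H_c-S$ at $q$ is negative semidefinite on a subspace of $T_F$ of dimension $q(W_F)$.
\item If $X$ is a join and $1\le i\le s$, then the Hessian of $H_c-h$ at $q$ is negative semidefinite on $T_F\cap\R^{V_i}$.
\end{enumerate}
\end{theorem}

We prove this in Section~\ref{sec:index}. A first consequence is
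\begin{equation}\label{eq:base}
 H_0(q)\ge S(q)\qquad(q\in P).
\end{equation}
Indeed, $q(W_F)\ge1$ on every face of positive dimension. So Theorem~\ref{thm:descent} applies with $r=0$, with $\Phi=H_0-S$, and with $Q$ the set of vertices of $P$, where $\Phi$ vanishes. (The stronger inequality $H_0\ge h$ is due to Anari, Oveis Gharan, and Vinzant~\cite{AOV}.)

\subsection{Proof of Theorem~\ref{thm:entropy}}

Let $D\subseteq\R^d$ be a closed ball containing $f(|X|)$. For $\lambda>0$, put
\[
 c_\sigma(y)=-\lambda\dist(y,f(\sigma)),\qquad\Phi(y,q)=H_{c(y)}(q)-S(q).
\]
Lemma~\ref{lem:maxent} shows that $\Phi$ has the regularity required in Section~\ref{sec:descent}.

\begin{lemma}\label{lem:fixed}
For every continuous $g:D\to P$, we have $\max_{y\in D}\Phi(y,g(y))\ge0$.
\end{lemma}

\begin{proof}
Let $Q$ be the set of points of $P$ with some coordinate equal to $1$; it is a union of faces. A face $F$ not contained in $Q$ has $q(W_F)=d+1$, so it is unstable by Theorem~\ref{thm:index}(a). By Theorem~\ref{thm:descent} with $r=d$, we may assume that $g(D)\subseteq Q$.

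For $0<\eta<1/|V|$ and $q\in Q$, let $p_\eta(q)$ be the probability vector proportional to
\[
 \bigl(\max\{q_v-1+\eta,0\}\bigr)_{v\in V}.
\]
Its support is a face of $X$: by the union bound, a random facet with marginal vector $q$ contains this support with positive probability. Thus $f\circ p_\eta\circ g$ is a continuous map from $D$ to itself. By Brouwer's theorem it has a fixed point $y_\eta$.

Let $\eta\to0$ along a sequence for which $y_\eta$ converges to a point $y$ and the support of $p_\eta(g(y_\eta))$ is a fixed face $\tau$. Then $y\in f(\tau)$, and $g(y)_v=1$ for all $v\in\tau$. Every distribution with marginal vector $g(y)$ therefore uses only facets $\sigma\supseteq\tau$, and these have $c_\sigma(y)=0$. Hence $\Phi(y,g(y))=H_0(g(y))-S(g(y))\ge0$ by~\eqref{eq:base}.
\end{proof}

Let $\Psi(y,q)=H_{c(y)}(q)-h(q)$. Put $\Gamma=s\log\beta_d$ in the case of a join, and $\Gamma=-(d+1)$ in the case of a matroid.

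\begin{lemma}\label{lem:loss}
For every continuous $g:D\to P$, we have $\max_{y\in D}\Psi(y,g(y))\ge\Gamma$.
\end{lemma}

\begin{proof}
We have $\Psi=\Phi+S-h$. For a matroid, the inequality $(1-t)\log(1-t)\ge-t$ gives $S-h\ge-(d+1)$, and Lemma~\ref{lem:fixed} completes the proof.

For a join, let $Q$ be the set of $q\in P$ with at most $d+1$ nonzero coordinates in each of $V_1,\ldots,V_s$. This is a union of faces. If a face $F$ is not contained in $Q$, then $|W_F\cap V_i|\ge d+2$ for some $i\ge1$, so $\dim(T_F\cap\R^{V_i})\ge d+1$. By Theorem~\ref{thm:index}(b), $F$ is unstable for $\Psi$. By Theorem~\ref{thm:descent}, we may assume that $g(D)\subseteq Q$.

The function $(1-t)\log(1-t)$ is convex and vanishes at $0$. So for $q\in Q$ and $i\ge1$,
\[
 \sum_{v\in V_i}(1-q_v)\log(1-q_v)\ge(d+1)\cdot\frac d{d+1}\log\frac d{d+1}=\log\beta_d.
\]
Thus $S-h\ge s\log\beta_d$ on $Q$, and Lemma~\ref{lem:fixed} again applies.
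\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
By Lemma~\ref{lem:loss}, for every $\lambda>0$ there are $y\in D$ and a distribution $\pi$ on $X(d)$ with marginal vector $q(y)$ such that
\[
 H(\pi)-\lambda\sum_\sigma\pi_\sigma\dist(y,f(\sigma))\ge h(q(y))+\Gamma.
\]
Since $H(\pi)\le\log|X(d)|$ and $h\ge0$, the sum is $O(1/\lambda)$. Any limit point $(y,\pi)$ as $\lambda\to\infty$ has $\pi$ supported on $G_y$, and satisfies the theorem.
\end{proof}

For a join, Jensen's inequality turns the conclusion of Theorem~\ref{thm:entropy} into a weighted count. Writing $q$ for $q(y)$, we have
\begin{equation}\label{eq:weighted}
 \sum_{\sigma\in G_y}\prod_{v\in\sigma}q_v\ge\exp\Bigl(\sum_{\sigma\in\supp\pi}\pi_\sigma\log\frac{\prod_{v\in\sigma}q_v}{\pi_\sigma}\Bigr)=\ee^{H(\pi)-h(q)}\ge\beta_d^{\,s}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:ray}}

Let $V_0$ be the vertex set of $K$, and let $Y=\conv f(|K|)$. Suppose that the theorem fails. Then for every $y\in Y$ there is a path $\gamma:[0,1]\to\R^d$ with $\gamma(0)=y$ and $\gamma(1)\notin Y$ such that the family $A_y$ of $(d-1)$-faces whose images meet $\gamma$ has $|A_y|<(n/(d+1))^d$.

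We turn this path into an extension of $f$ to a cone over $K$. Consider the homotopy
\[
 (x,t)\mapsto f(x)+y-\gamma(t).
\]
It starts at $f$, and it takes the value $y$ exactly when $f(x)=\gamma(t)$. It ends at a map into the convex set $Y+y-\gamma(1)$, which does not contain $y$. Follow it by a linear contraction to a point of that set. The result is an extension of $f$ to a cone over $K$ with a new apex $w$, such that $y\notin f(\sigma\cup\{w\})$ for every $(d-1)$-face $\sigma\notin A_y$. These images are compact, so they all miss an open neighborhood of $y$.

Choose finitely many such neighborhoods covering $Y$, together with their cones. Add the open set $\R^d\setminus Y$, together with a cone mapped into $Y$ and the empty family of faces. Let $V_1$ be the set of all the apexes. We have extended $f$ to the join of type $d$ on $V_0\cup V_1$. We also have an open cover $(U_w)_{w\in V_1}$ of $\R^d$ and families $A_w$ with $|A_w|<(n/(d+1))^d$ such that
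\[
 y\in U_w\ \text{ and }\ \sigma\cup\{w\}\in G_y\quad\Longrightarrow\quad\sigma\in A_w.
\]

Let $q_v(y)=d/n$ for $v\in V_0$, and let $(q_w(y))_{w\in V_1}$ be a partition of unity subordinate to the cover. This defines a continuous map $q:\R^d\to P$. Applying~\eqref{eq:weighted} with $s=1$, we find $y$ such that
\[
 \beta_d\le\Bigl(\frac dn\Bigr)^d\sum_{w\in V_1}q_w(y)\,|A_w|<\Bigl(\frac dn\Bigr)^d\Bigl(\frac n{d+1}\Bigr)^d=\beta_d,
\]
a contradiction.\qed

\subsection{Proof of Theorem~\ref{thm:matroid}}

Put $m=d+1$. For~(a), let $q$ be the marginal vector of the uniform distribution on $X(d)$. As in~\cite{AOV}, subadditivity of entropy gives
\[
 \log|X(d)|\le h(q)-\sum_v(1-q_v)\log(1-q_v)\le h(q)+m.
\]
Theorem~\ref{thm:entropy} gives a point $y$ with $\log|G_y|\ge h(q)-m$, and~(a) follows.

For~(b) we use a theorem of Kahn~\cite{Kahn}. A \emph{fractional matching} of a hypergraph assigns nonnegative weights to its edges so that the edges at each vertex have total weight at most one.

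\begin{theorem}[Kahn]\label{thm:kahn}
For all $m$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose that an $m$-uniform hypergraph has a fractional matching of total weight $t$ in which the edges containing any two distinct vertices have total weight at most $\delta$. Then it has a matching with at least $(1-\varepsilon)t$ edges.
\end{theorem}

Let $U$ be the union of $b\ge2$ disjoint bases, and let $q=\one_U/b\in P$. Theorem~\ref{thm:entropy} gives a point $y$ and a distribution $\pi$ on $G_y$ with marginal vector $q$ and $H(\pi)\ge m\log b-m$. It is supported on $m$-subsets of $U$, of which there are at most $(mb)^m/m!\le(\ee b)^m$.

Let $A=\{\sigma:\pi_\sigma>b^{1/2-m}\}$, so that $|A|\le b^{m-1/2}$. Conditioning on whether $\sigma\in A$ gives
\[
 H(\pi)\le\log2+\pi(A)\bigl(m-\tfrac12\bigr)\log b+(1-\pi(A))\,m(1+\log b).
\]
Comparing the two bounds yields $\pi(A)\le(4m+2)/\log b$.

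The weights $b\pi_\sigma$, for $\sigma\in G_y\setminus A$, form a fractional matching of total weight $(1-\pi(A))b$. The edges containing two given vertices have total weight at most
\[
 b\cdot b^{1/2-m}(mb)^{m-2}=m^{m-2}b^{-1/2}.
\]
By Theorem~\ref{thm:kahn}, $G_y$ contains $(1-o(1))b$ disjoint bases.\qed

\subsection{Upper bounds}

The following construction is a randomized, max-times relative of the one in~\cite{BMN}.

\begin{proposition}\label{prop:upper}
For every doubly stochastic $(d+1)\times(d+1)$ matrix $A$, we have $c_d^{\mathrm{col}}\le\per A$. Moreover, joins of every type admit maps with $\ov(f)\le(\theta_d+o(1))|X(d)|$ as the sizes of all parts tend to infinity.
\end{proposition}

\begin{proof}
By continuity we may assume that $A$ has positive entries. Index its rows and columns by $0,\ldots,d$, and let $X$ be the complete $(d+1)$-partite complex with parts of size $n$. For $v\in V_i$ and $0\le j\le d$, put $Z^v_j=A_{ij}/E^v_j$, where the $E^v_j$ are independent exponential variables of mean one. Identify $\R^d$ with the positive vectors in $\R^{d+1}$ modulo scaling, and define
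\[
 f(x)=\Bigl(\max_{v\in V}x_vZ^v_j\Bigr)_{0\le j\le d}.
\]

Fix a positive vector $y$, and put $z_j=1/y_j$. Say that $v$ has \emph{label} $j$ if $z_jZ^v_j=\max_lz_lZ^v_l$. If $f(x)$ is proportional to $y$, then a vertex attaining the maximum in coordinate $j$ has label $j$. So every facet in $G_y$ carries all $d+1$ labels. Almost surely, for every $y$, at most $\binom{d+1}2$ vertices have more than one label, because the ratios $Z^v_j/Z^v_l$ differ for different $v$. These vertices lie in $O(n^d)$ facets.

A vertex of $V_i$ has label $j$ with probability $A_{ij}z_j/(Az)_i$. Having a given label means that $Z^v$ lies in an intersection of $d$ half-spaces. By the uniform law of large numbers~\cite{VC}, the frequencies of the labels converge to these probabilities uniformly in $y$. Hence, with probability tending to one, every $y$ satisfies
\[
 \frac{|G_y|}{n^{d+1}}\le\per A\cdot\frac{\prod_jz_j}{\prod_i(Az)_i}+o(1)\le\per A+o(1).
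\]
The last step uses $(Az)_i\ge\prod_jz_j^{A_{ij}}$ and the column sums of $A$.

For the second assertion, use the same construction with $Z^v_j=1/E^v_j$ for all $v$. Label $j$ then has the same probability $p_j$ in every part, so $|G_y|/|X(d)|\le(d+1)!\prod_jp_j+o(1)\le\theta_d+o(1)$.
\end{proof}

\section{The Hessian of the entropy}\label{sec:index}

It remains to prove Theorem~\ref{thm:index}. Fix $F$, $q$, and $c$ as there. Let $\sigma$ be drawn from the distribution attaining $H_c(q)$, and let $C$ be the covariance matrix of $\one_\sigma$. By Lemma~\ref{lem:maxent} and~\eqref{eq:S}, the Hessian form of $H_c-S$ on $T_F$ is
\[
 \sum_WB_W(x)-x\tp C^{-1}x,
\]
where the sum is over the blocks of $F$, and
\[
 B_W(x)=\begin{cases}\displaystyle\sum_{v\in W}\frac{x_v^2}{q_v}&\text{if }W\subseteq V_0,\\[14pt]
 \displaystyle\sum_{v\in W}\frac{1-2q_v}{q_v(1-q_v)}\,x_v^2&\text{if }W\cap V_0=\varnothing.\end{cases}
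\]
At most one block is of the first kind. A form of the second kind need not be positive semidefinite, and the next lemma replaces it by one that is. When $q(W)=1$, the form is already positive semidefinite on $T_F$; this is Vontobel's concavity theorem for the Bethe entropy~\cite{Vontobel}.

\begin{lemma}\label{lem:block}
For every block $W$ disjoint from $V_0$, there is a positive semidefinite quadratic form $\widehat B_W\ge B_W$ on $T_F$ such that
\[
 \E\,\widehat B_W(\one_\sigma-q)\le|W|-1-q(W).
\]
\end{lemma}

\begin{proof}
Put $\ell=q(W)$, $U=\{v\in W:q_v>1/2\}$, $R=W\setminus U$, and $t=q(R)$. Let $B^+$ be the part of the sum defining $B_W$ that is indexed by $R$. It is positive semidefinite and at least $B_W$. Since $C_{vv}=q_v(1-q_v)$,
\begin{equation}\label{eq:plus}
 \E\,B^+(\one_\sigma-q)=|R|-2t=|W|-(|U|+2t).
\end{equation}
So we may take $\widehat B_W=B^+$ if $|U|+2t\ge\ell+1$. This condition is clear if $|U|\ge\ell+1$, or if $|U|=\ell$ and $t\ge1/2$. It also holds if $|U|\le\ell-1$, because then $t\ge\ell-|U|\ge1$.

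The remaining case is $|U|=\ell$ and $t<1/2$. Here
\[
 0<t=\sum_{v\in R}q_v=\sum_{v\in U}(1-q_v).
\]
For $0<p<1/2$ put $\psi(p)=p(1-p)/(1-2p)$. Then
\[
 B_W(x)=\sum_{v\in R}\frac{x_v^2}{\psi(q_v)}-\sum_{v\in U}\frac{x_v^2}{\psi(1-q_v)}.
\]
Since $\psi(p)/p$ is increasing, both $\sum_{v\in R}\psi(q_v)$ and $\sum_{v\in U}\psi(1-q_v)$ are at most $\psi(t)$. On $T_F$ we have $x(U)=-x(R)$. So by the Cauchy--Schwarz inequality, each of the two sums in the last display is at least $x(R)^2/\psi(t)$. It follows that
\[
 \widehat B_W(x)=B^+(x)-\frac{x(R)^2}{\psi(t)}
\]
is positive semidefinite and at least $B_W$.

The random variable $|\sigma\cap R|$ is a nonnegative integer with mean $t$, so its variance is at least $t-t^2$. By~\eqref{eq:plus},
\[
 \E\,\widehat B_W(\one_\sigma-q)\le|R|-2t-\frac{t(1-t)}{\psi(t)}=|R|-1=|W|-1-\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
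(a) Put $N=\dim T_F$ and $\rho=q(W_F)$. By~\eqref{eq:tangent} and~\eqref{eq:rank},
\[
 N=\sum_W(|W|-1)\ge\sum_Wq(W)=\rho.
\]
For a block $W\subseteq V_0$, let $\widehat B_W=B_W$. This form is positive semidefinite, and
\[
 \E\,\widehat B_W(\one_\sigma-q)=\sum_{v\in W}(1-q_v)=|W|-q(W).
\]
For the other blocks, take $\widehat B_W$ from Lemma~\ref{lem:block}. Let $\widehat B$ be the self-adjoint operator on $T_F$ representing $\sum_W\widehat B_W$. Since at most one block lies in $V_0$,
\[
 \tr\bigl(C^{1/2}\widehat BC^{1/2}\bigr)=\sum_W\E\,\widehat B_W(\one_\sigma-q)\le N-\rho+1.
\]
The operator $C^{1/2}\widehat BC^{1/2}$ is positive semidefinite, and $N-\rho+1\ge1$. It therefore has at most $N-\rho$ eigenvalues greater than $1$. Hence $C^{1/2}\widehat BC^{1/2}-I$ is negative semidefinite on a subspace of dimension $\rho$. So is the congruent operator $\widehat B-C^{-1}$, and its quadratic form is at least the Hessian form of $H_c-S$.

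(b) Let $x\in T_F\cap\R^{V_i}$ be nonzero, and put $W=W_F\cap V_i$. Then $q(W)=1$, and $\sigma$ contains exactly one vertex of $W$. Define $z_v=x_v/q_v$ for $v\in W$, and $z_v=0$ otherwise. The random variable $z\cdot\one_\sigma$ has mean $x(W)=0$, so
\[
 z\tp Cz=\Var(z\cdot\one_\sigma)=\sum_{v\in W}\frac{x_v^2}{q_v}=z\cdot x.
\]
Since $x$ lies in the range of $C$, the Cauchy--Schwarz inequality gives $(z\cdot x)^2\le(z\tp Cz)(x\tp C^{-1}x)$. Hence $\sum_{v\in W}x_v^2/q_v-x\tp C^{-1}x\le0$. The left side is the Hessian form of $H_c-h$ at $x$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsubsection*{Centerpoints.}

For the $d$-skeleton of the simplex on $n$ vertices, the proof of Theorem~\ref{thm:join} gives a distribution on $G_y$ in which every vertex has probability $(d+1)/n$. Every set of fewer than $n/(d+1)$ vertices is therefore disjoint from some member of $G_y$. So the point of overlap can be chosen to be a centerpoint as well, in the topological sense of Karasev~\cite{KarasevCenter}.

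\subsubsection*{The colorful constant.}

The natural common strengthening of Theorem~\ref{thm:join} for all types is the following.

\begin{question}\label{q:col}
Is $c_d^{\mathrm{col}}=\theta_d$ for every $d$?
\end{question}

Theorem~\ref{thm:join} attains the constant $\theta_d$ when $d$ of the $d+1$ colors are merged into one. In general it is within a factor $\sqrt{d+1}$ of it. By Proposition~\ref{prop:upper}, a positive answer would imply that $\per A\ge m!/m^m$ for every doubly stochastic $m\times m$ matrix $A$. This is van der Waerden's conjecture, proved by Egorychev~\cite{Egorychev} and Falikman~\cite{Falikman}. Our argument recovers only the weaker bound $\per A\ge(1-1/m)^{(m-1)^2}$.

\subsubsection*{Matroids.}

We know of no matroid of rank $d+1$ for which the fraction in Theorem~\ref{thm:matroid}(a) is smaller than $\theta_d$.

\begin{question}
Does every continuous map from a matroid $X$ of rank $d+1$ to $\R^d$ satisfy $\ov(f)\ge\theta_d|X(d)|$?
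\end{question}

\end{document}
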